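# Near-extremizers of the logarithmic Sobolev and Talagrand inequalities are low-entropy mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eldan, Lehec and Shenfeld asked whether every measure on $\mathbb R^n$ with Gaussian log-Sobolev deficit $\delta$ lies within squared Wasserstein distance $C\delta$ of a Gaussian mixture whose mixing measure has Shannon entropy at most $C\delta$, with $C$ universal. We prove that it does. The statement also holds in relative entropy and in relative Fisher information, and the underlying decomposition characterizes the deficit up to universal factors. The Wasserstein and entropy versions extend to the deficit in Talagrand's inequality, answering a question of Mikulincer, and to every strongly log-concave reference measure. The proof relaxes Shannon entropy by means of a rate–distortion Lagrangian.

## 1. Introduction

We write $H(\rho|\sigma)$ for relative entropy, $J(\rho|\sigma)=\int|\nabla\log\frac{d\rho}{d\sigma}|^2d\rho$ for relative Fisher information, $W_2$ for the quadratic Wasserstein distance, $S$ for Shannon entropy, $I(\cdot\,;\cdot)$ for mutual information, and $b(\rho)$ for the barycenter of $\rho$.

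A probability measure $\sigma=e^{-\varphi}dx$ on $\mathbb R^n$ is *$\alpha$-log-concave* if $\varphi\in C^2$ and $\nabla^2\varphi\succeq\alpha\,\mathrm{Id}$. Its *tilts* are the probability measures $\sigma_m\propto e^{\langle m,x\rangle}\sigma$. For the standard Gaussian $\gamma$, the tilts $\gamma_m=N(m,\mathrm{Id})$ are its translates.

Throughout, $\pi$ is $1$-log-concave and $\mu$ is a probability measure with $H(\mu|\pi)<\infty$. The logarithmic Sobolev and Talagrand inequalities say that the deficits

$$\delta_{LS}(\mu)=\tfrac12J(\mu|\pi)-H(\mu|\pi),\qquad \delta_T(\mu)=H(\mu|\pi)-\tfrac12W_2^2(\mu,\pi)$$

are nonnegative.

### The problem and previous results

For $\pi=\gamma$, both deficits vanish exactly on the translates of $\gamma$. Eldan, Lehec and Shenfeld [ELS] observed that $\delta_{LS}(p*\gamma)\le S(p)$ for discrete $p$. They deduced that a small deficit does not force Wasserstein closeness to any single translate, and asked whether such mixtures are the only obstruction.

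> **Question** [ELS, Question 7]. Is there a universal $C$ such that every $\mu$ admits a discrete probability measure $p$ with $S(p)\le C\delta_{LS}(\mu)$ and $W_2^2(\mu,p*\gamma)\le C\delta_{LS}(\mu)$?

They also asked whether $W_2^2$ can be replaced by relative entropy or Fisher information. To our knowledge, the best previous results are the following.

- In [ELS] it is shown that $W_2^2(\mu,\nu*\gamma)\le Cn^{1/3}\delta_{LS}^{2/3}$ for some $\nu$. Mikulincer [M] strengthened this to $H(\mu|\nu*\gamma)\le C\max\{\delta,n^{1/3}\delta^{2/3}\}$ for either deficit $\delta$, and asked whether the dimension can be removed for $\delta_T$. Neither result bounds the entropy of $\nu$.
- Dimension-free entropic or Wasserstein bounds are known when $\mu$ satisfies a Poincaré inequality [FIL, M].
- Dolbeault, Esteban, Figalli, Frank and Loss [DEFFL] proved dimension-free stability of the Gaussian log-Sobolev inequality in Hellinger distance. That distance is bounded and controls neither $W_2$ nor $H$.
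- For general $\pi$, Kristály and Pîrvuceanu [KP] and Machado and Ramos [MR] derived $L^1$ stability estimates from the Prékopa–Leindler inequality, with constants depending on $n$.

### New results

Our main estimate uses a third deficit,

$$D(\mu)=H(\mu|\pi)-2H(\mu*\gamma\,|\,\pi*\gamma).$$

For $\pi=\gamma$ this is twice the Shannon–Stam deficit of the pair $(\mu,\gamma)$. Put $C_0=3600$. We have not optimized constants.

**Theorem 1.** *We have*

$$0\le D(\mu)\le\min\{\delta_{LS}(\mu),\,4\delta_T(\mu)\}.\tag{1.1}$$

*Moreover, there are distinct vectors $m_1,\dots,m_N$ and a Borel partition $\Omega_1,\dots,\Omega_N$ of $\mathbb R^n$, with $p_i=\mu(\Omega_i)>0$ and $\mu_i=\mu(\,\cdot\,|\Omega_i)$, such that*

$$S(p)+\sum_ip_iH(\mu_i|\pi_{m_i})\le C_0D(\mu).\tag{1.2}$$

*Consequently the mixture $\hat\mu=\sum_ip_i\pi_{m_i}$ satisfies*

$$S(p)+\max\{H(\mu|\hat\mu),\tfrac12W_2^2(\mu,\hat\mu)\}\le C_0\min\{\delta_{LS}(\mu),4\delta_T(\mu)\}.\tag{1.3}$$

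For $\pi=\gamma$ we have $\hat\mu=p*\gamma$, where $p$ gives mass $p_i$ to $m_i$. So (1.3) answers the Question, its relative entropy version, and Mikulincer's question. Combined with the reverse log-Sobolev inequality of Eldan and Ledoux, it also gives the dimension-free structure theorem for measures of low gradient complexity conjectured in [EL].

The next theorem gives the Fisher information version and a converse.

**Theorem 2.** *Let $\pi=\gamma$, $J(\mu|\gamma)<\infty$ and $C_1=1+6C_0$. There is a finitely supported probability measure $q$ with*

$$S(q)+H(\mu|q*\gamma)+\tfrac12J(\mu|q*\gamma)\le C_1\delta_{LS}(\mu).\tag{1.4}$$

*Moreover, with infima over all finite mixtures $\mu=\sum_jw_j\nu_j$ and all vectors $m_j$,*

$$D(\mu)\le\inf\Big\{S(w)+\sum_jw_jH(\nu_j|\gamma_{m_j})\Big\}\le C_0D(\mu),\tag{1.5}$$

$$\delta_{LS}(\mu)\le\inf\Big\{S(w)+\tfrac12\sum_jw_jJ(\nu_j|\gamma_{m_j})\Big\}\le C_1\delta_{LS}(\mu).\tag{1.6}$$

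Section 7 derives three further dimension-free results: Hellinger stability for every $\pi$, entropic stability for subgaussian measures, and a refinement of hypercontractivity.

### The idea

The Shannon entropy of a discrete measure $\nu$ is $\int H(\delta_v|\nu)\,d\nu(v)$, where $\delta_v$ is the point mass at $v$. For diffuse $\nu$ this is infinite, because absolute continuity fails. Dupuis and Mao [DM] remove the requirement of absolute continuity by taking the infimal convolution of relative entropy with a transport cost, and they exploit its dual formula.

We substitute for $H(\delta_v|\nu)$ a rate–distortion Lagrangian, which has the form of their divergence at a point mass and gives a *relaxed entropy*. Its infimal form bounds it by a mutual information. Its dual form lets us round it to a true Shannon entropy with only a multiplicative loss. We apply this to a random vector $V$ that estimates which tilt a sample of $\mu$ came from, and whose relaxed entropy turns out to be $O(D(\mu))$.

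## 2. Preliminaries

Let $\sigma$ be $\alpha$-log-concave, $H(\rho|\sigma)<\infty$ and $d=b(\rho)-b(\sigma)$. We use the following standard facts [BGL, BL, OV]. The measure $\rho$ has a finite second moment, and

$$\tfrac\alpha2|d|^2\le\tfrac\alpha2W_2^2(\rho,\sigma)\le H(\rho|\sigma)\le\tfrac1{2\alpha}J(\rho|\sigma),\tag{2.1}$$

$$\mathrm{Cov}(\sigma)\preceq\alpha^{-1}\mathrm{Id},\qquad\log\int e^{\langle z,x-b(\sigma)\rangle}d\sigma(x)\le\frac{|z|^2}{2\alpha}.\tag{2.2}$$

The convolution $\sigma*N(0,s\,\mathrm{Id})$ is $\frac{\alpha}{1+\alpha s}$-log-concave.

If $J(\rho|\sigma)<\infty$ and $(\xi,\xi')$ is an optimal coupling of $(\rho,\sigma)$, displacement convexity gives the inequality underlying the HWI inequality ([OV], [AGS, Chapter 10]):

$$H(\rho|\sigma)\le\mathbb E\big\langle\nabla\log\tfrac{d\rho}{d\sigma}(\xi),\xi-\xi'\big\rangle-\tfrac\alpha2\mathbb E|\xi-\xi'|^2.\tag{2.3}$$

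**Lemma 3.** *For every $z\in\mathbb R^n$,*

$$H(\rho|\sigma_z)\le H(\rho|\sigma)-\langle z,d\rangle+\frac{|z|^2}{2\alpha}\le2H(\rho|\sigma)+\frac{|z|^2}\alpha.\tag{2.4}$$

*If $J(\rho|\sigma)<\infty$, then*

$$\int\big|\nabla\log\tfrac{d\rho}{d\sigma}-\alpha d\big|^2d\rho\le2\big(J(\rho|\sigma)-\alpha^2|d|^2\big).\tag{2.5}$$

*Proof.* The first inequality in (2.4) follows from (2.2). The second follows from $-\langle z,d\rangle\le\frac{|z|^2}{2\alpha}+\frac\alpha2|d|^2$ and (2.1).

For (2.5), put $\Delta=\xi-\xi'$, so that $\mathbb E\Delta=d$. By (2.3) and (2.1) respectively,

$$\mathbb E\big|\nabla\log\tfrac{d\rho}{d\sigma}(\xi)-\alpha\Delta\big|^2\le J(\rho|\sigma)-2\alpha H(\rho|\sigma),$$

$$\mathbb E|\alpha\Delta-\alpha d|^2\le2\alpha H(\rho|\sigma)-\alpha^2|d|^2.$$

Now use $|x+y|^2\le2|x|^2+2|y|^2$. ∎

**Gaussian observations.** Let $Y$ be a sample of $\rho$ plus independent noise with law $\mathcal N=N(0,s\,\mathrm{Id})$. The posterior given $Y=y$ is $\rho^y\propto e^{-|x-y|^2/2s}\rho$. The measure $\sigma^y$, defined in the same way, is $(\alpha+1/s)$-log-concave. The chain rule and differentiation under the integral give

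$$H(\rho|\sigma)=H(\rho*\mathcal N|\sigma*\mathcal N)+\mathbb EH(\rho^Y|\sigma^Y),\tag{2.6}$$

$$b(\rho^y)-b(\sigma^y)=s\,\nabla\log\frac{d(\rho*\mathcal N)}{d(\sigma*\mathcal N)}(y),\qquad\nabla\log\frac{d\rho^y}{d\sigma^y}=\nabla\log\frac{d\rho}{d\sigma}.\tag{2.7}$$

## 3. The relaxed entropy

Let $c(v,z)=|v-z|^2/8$. The Dupuis–Mao infimal convolution for this cost is

$$\mathcal G(\rho\|\nu)=\inf_\eta\big\{\tfrac18W_2^2(\rho,\eta)+H(\eta|\nu)\big\}.$$

The costs in [DM] satisfy the triangle inequality, and ours does not. However, we need only point masses $\rho$, for which the duality is the Gibbs variational formula:

$$r(v):=\mathcal G(\delta_v\|\nu)=\inf_\eta\Big\{\int c(v,z)\,d\eta(z)+H(\eta|\nu)\Big\}=-\log\int e^{-c(v,z)}d\nu(z).\tag{3.1}$$

For a square-integrable random vector $V$ with law $\nu$, define its **relaxed entropy** by

$$\mathcal S(V)=\mathbb E\,r(V)\in[0,\infty).$$

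**Lemma 4.** *If $U=V+2G'$ with $G'\sim\gamma$ independent of $V$, then $\mathcal S(V)\le3I(V;U)$.*

*Proof.* Let $\mathrm{mmse}(s)$ be the minimal mean square error in estimating $V$ from $\sqrt sV+G'$. It is nonincreasing, and $I(V;U)=\frac12\int_0^{1/4}\mathrm{mmse}(s)\,ds$ by [GSV]. Hence $\mathrm{mmse}(1/4)\le8I(V;U)$.

Let $V'$ be a conditionally independent copy of $V$ given $U$. In (3.1), take $\eta$ to be the law of $V'$ given $V=v$. Averaging over $v$ and using data processing,

$$\mathcal S(V)\le\tfrac18\mathbb E|V-V'|^2+I(V;V')\le\tfrac14\mathrm{mmse}(1/4)+I(V;U)\le3I(V;U).\qquad∎$$

The next proof uses a random codebook, as in one-shot rate–distortion theory [KZ, LE]. The bounds there have additive losses, which we must avoid because the deficit may be arbitrarily small.

**Lemma 5 (rounding).** *There is a Borel function $Z$ of $V$, taking finitely many values in $\mathbb R^n$, such that*

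$$S(Z)+\tfrac18\mathbb E|V-Z|^2\le21\,\mathcal S(V).$$

*Proof.* Put $\varepsilon=\mathcal S(V)$. If $\varepsilon=0$, then $V$ is almost surely constant by (3.1), and there is nothing to prove. Assume $\varepsilon>0$.

It suffices to find countably many points $z_k$ and numbers $\ell_k\ge0$ with

$$\Phi:=\mathbb E\inf_k\{c(V,z_k)+\ell_k\}+\log\sum_ke^{-\ell_k}<21\varepsilon.\tag{3.2}$$

Indeed, by dominated convergence (3.2) then holds for a finite subfamily. Let $K$ be the first minimizing index in that subfamily, and put $Z=z_K$. Gibbs' inequality gives $S(Z)\le S(K)\le\mathbb E\ell_K+\log\sum_ke^{-\ell_k}$, and the lemma follows.

Draw $z_1,z_2,\dots$ independently from $\nu$, and write $\mathbb E_z$ for expectation over this choice. Fix $v$ and let

$$B_v=\{z:c(v,z)\le r(v)+\log2\}.$$

By (3.1), $e^{-r(v)}\le\nu(B_v)+\frac12e^{-r(v)}$. So the first $k$ with $z_k\in B_v$ has mean at most $2e^{r(v)}$. Jensen's inequality gives

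$$\mathbb E_z\inf_{k\ge1}\{c(v,z_k)+2\log k\}\le3r(v)+3\log2.\tag{3.3}$$

*Case $\varepsilon\ge1/2$.* Take $\ell_k=2\log k$. Since $\sum_kk^{-2}<2$, we get $\mathbb E_z\Phi\le3\varepsilon+4\log2<9\varepsilon$.

*Case $\varepsilon<1/2$.* Put $L=\log(1/\varepsilon)>\log2$. Add a deterministic point $z_0$ with $r(z_0)\le\varepsilon$. Take $\ell_0=0$, and $\ell_k=L+2\log k$ for $k\ge1$. Then $\log\sum_ke^{-\ell_k}<2\varepsilon$.

Set $\tau(v)=\min\{c(v,z_0)/4,\,L\}$. By (3.3) and $L+3\log2\le4L$,

$$\mathbb E_z\inf_{k\ge0}\{c(v,z_k)+\ell_k\}\le\min\{c(v,z_0),\,4L+3r(v)\}\le4\tau(v)+3r(v).\tag{3.4}$$

For every $z$, at least one of $c(v,z)$ and $c(z_0,z)$ is at least $c(v,z_0)/4$. Therefore

$$e^{-c(v,z)}+e^{-c(z_0,z)}\le1+e^{-\tau(v)}.$$

Integrating against $\nu$ gives $e^{-r(v)}\le e^{-\tau(v)}+1-e^{-r(z_0)}\le e^{-\tau(v)}+\varepsilon$. The function $t\mapsto\log(1+\varepsilon e^t)$ has derivative at most $1/2$ on $[0,L]$, so

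$$r(v)\ge\tau(v)-\log(1+\varepsilon e^{\tau(v)})\ge\tfrac12\tau(v)-\varepsilon.$$

Thus $\mathbb E\tau(V)\le4\varepsilon$, and (3.4) gives $\mathbb E_z\Phi<16\varepsilon+3\varepsilon+2\varepsilon=21\varepsilon$.

In both cases some realization satisfies (3.2). ∎

## 4. The decomposition

We now prove Theorem 1, except for the bound $D\le4\delta_T$, which is proved in Section 5.

Write $D=D(\mu)$. Let $X\sim\mu$ and $Y=X+G$, with $G\sim\gamma$ independent of $X$. In this section $\mu^y,\pi^y$ denote posteriors for noise variance $1$. Put

$$u(y)=b(\mu^y)-b(\pi^y),\qquad A=\mathbb EH(\mu^Y|\pi^Y),\qquad B=H(\mu*\gamma|\pi*\gamma).$$

By (2.6), $H(\mu|\pi)=A+B$ and $D=A-B$.

### Step 1. The posteriors are close to tilts

The measure $\pi*\gamma$ is $\frac12$-log-concave, and $\pi^y$ is $2$-log-concave. Hence (2.1) and (2.7) give

$$B\le\mathbb E|u(Y)|^2\le A\le\tfrac14J(\mu|\pi).\tag{4.1}$$

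It follows that $D\ge0$, that $\delta_{LS}(\mu)\ge2A-(A+B)=D$, and that

$$H(\mu|\pi)\le2\,\mathbb EH(\mu^Y|\pi^Y).\tag{4.2}$$

Define the square-integrable vectors

$$\Theta=2u(Y),\qquad V=\mathbb E[\Theta\,|\,X].$$

The first inequality in (2.4), with $\alpha=2$, together with (4.1) gives

$$\mathbb EH\big(\mu^Y|(\pi^Y)_\Theta\big)\le A-\mathbb E|u(Y)|^2\le D.\tag{4.3}$$

### Step 2. The tilt is nearly a function of $X$

We claim that

$$\mathbb E|\Theta-V|^2\le24D.\tag{4.4}$$

Write $G=\xi_1+\xi_2$, where $\xi_1,\xi_2$ have law $N(0,\frac12\mathrm{Id})$ and $X,\xi_1,\xi_2$ are independent. Put $R=X+\xi_1$, so that $Y=R+\xi_2$. Let $\tilde\mu,\tilde\pi$ be the convolutions of $\mu,\pi$ with $N(0,\frac12\mathrm{Id})$, and let $g=\nabla\log(d\tilde\mu/d\tilde\pi)$.

First regard $R$ as an observation of $X$. The posterior of $\pi$ is $3$-log-concave, and by (2.7) the two posterior barycenters differ by $g(R)/2$. By (2.6) and (2.1),

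$$H(\mu|\pi)-H(\tilde\mu|\tilde\pi)\ge\tfrac38\mathbb E|g(R)|^2.$$

In particular, $g(R)$ is square integrable.

Next regard $Y$ as an observation of $R$. Since $\tilde\pi$ is $\frac23$-log-concave, its posterior is $\frac83$-log-concave. By (2.7), the posterior barycenters of $\tilde\mu$ and $\tilde\pi$ differ by $u(Y)/2$. Hence

$$H(\tilde\mu|\tilde\pi)-B\ge\tfrac13\mathbb E|u(Y)|^2.$$

Adding these two inequalities gives a lower bound on $A$. Since $B\le\mathbb E|u(Y)|^2$, we obtain

$$D\ge\tfrac38\Big(\mathbb E|g(R)|^2-\tfrac{16}9\mathbb E|u(Y)|^2\Big).$$

Now apply (2.5), with $\alpha=8/3$, to the posteriors of $\tilde\mu$ and $\tilde\pi$ given $Y$. The gradient of their log-density ratio is $g$. Averaging over $Y$ gives

$$\mathbb E\big|g(R)-\tfrac43u(Y)\big|^2\le2\Big(\mathbb E|g(R)|^2-\tfrac{16}9\mathbb E|u(Y)|^2\Big)\le\tfrac{16}3D.$$

Equivalently, $\mathbb E|\frac32g(R)-\Theta|^2\le12D$.

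Let $Y'=R-\xi_2$ and $\Theta'=2u(Y')$. The pair $(R,Y')$ has the same law as $(R,Y)$, so the triangle inequality gives $\mathbb E|\Theta-\Theta'|^2\le48D$. The vectors $\xi_1+\xi_2$ and $\xi_1-\xi_2$ are independent standard Gaussians. Thus $\Theta,\Theta'$ are conditionally independent and identically distributed given $X$, and $\mathbb E|\Theta-\Theta'|^2=2\mathbb E|\Theta-V|^2$. This proves (4.4).

### Step 3. The vector $V$ has small relaxed entropy

We average the deficit over a mixture, in the spirit of Austin's decrement argument [A]. Let $U$ be any random variable such that $I(U;X)<\infty$ and $(U,X)$ is independent of $G$. Conditioning on $U$ raises the averages of the two relative entropies in $D$ by $I(U;X)$ and $I(U;Y)$ respectively. Therefore

$$\mathbb ED\big(\mathrm{Law}(X|U)\big)=D+I(U;X)-2I(U;Y).\tag{4.5}$$

The left side is nonnegative by Step 1. Since $I(U;Y)=I(U;X)-I(U;X|Y)$, it follows that

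$$I(U;X)\le D+2I(U;X|Y).$$

Take $U=V+2G'$, with $G'\sim\gamma$ independent of $(X,G)$. Then $I(U;X)=I(U;V)\le\mathbb E|V|^2/8<\infty$. Because $\Theta$ is a function of $Y$,

$$I(U;X|Y)\le\mathbb EH\big(N(V,4\,\mathrm{Id})\,|\,N(\Theta,4\,\mathrm{Id})\big)=\tfrac18\mathbb E|V-\Theta|^2\le3D.$$

Hence $I(U;V)\le7D$, and Lemma 4 gives $\mathcal S(V)\le21D$. By Lemma 5, there is a finitely valued Borel function $Z$ of $X$ with

$$S(Z)+\tfrac18\mathbb E|V-Z|^2\le441D.\tag{4.6}$$

### Step 4. The partition

After modifying $Z$ on a null set, we may assume that all its values $m_i$ have positive probability. Let $\Omega_i$ be the corresponding level sets, and put $\bar H=\sum_ip_iH(\mu_i|\pi_{m_i})$. Each term is finite because $\mu_i\le\mu/p_i$.

Let $\mu^{Z,Y}$ be the law of $X$ given $(Z,Y)$. Each $\pi_{m_i}$ is $1$-log-concave, and $(\pi_m)^y=(\pi^y)_m$. Apply (4.2) to each pair $(\mu_i,\pi_{m_i})$. Then apply (2.4) with $\sigma=(\pi^Y)_\Theta$, $z=Z-\Theta$ and $\alpha=2$. This gives

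$$\bar H\le2\,\mathbb EH\big(\mu^{Z,Y}|(\pi^Y)_Z\big)\le4\,\mathbb EH\big(\mu^{Z,Y}|(\pi^Y)_\Theta\big)+\mathbb E|Z-\Theta|^2.$$

By the chain rule and (4.3),

$$\mathbb EH\big(\mu^{Z,Y}|(\pi^Y)_\Theta\big)=I(Z;X|Y)+\mathbb EH\big(\mu^Y|(\pi^Y)_\Theta\big)\le S(Z)+D.$$

Since $Z-V$ is a function of $X$, it is orthogonal to $\Theta-V$. So (4.4) gives $\mathbb E|Z-\Theta|^2\le\mathbb E|Z-V|^2+24D$. Using (4.6), we conclude that

$$S(Z)+\bar H\le5S(Z)+\mathbb E|Z-V|^2+28D\le(8\cdot441+28)D\le C_0D.$$

This is (1.2). Joint convexity of $H$ and of $W_2^2$, together with (2.1), gives $H(\mu|\hat\mu)\le\bar H$ and $\frac12W_2^2(\mu,\hat\mu)\le\bar H$. So (1.3) follows from (1.1) and (1.2).

## 5. Comparison with Talagrand's deficit

We prove $D\le4\delta_T$ by extending the coupling of Lehec [L] and Mikulincer [M] to non-Gaussian $\pi$.

We recall some facts from [F, L]. If $H(\rho|\gamma)<\infty$, the *Föllmer process* $(X_t)_{0\le t\le1}$ of $\rho$ is the Brownian bridge from $0$ to a random endpoint with law $\rho$. It solves

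$$dX_t=g^\rho_t(X_t)\,dt+d\beta_t,\qquad g_t^\rho(y)=\frac{\mathbb E[X_1|X_t=y]-y}{1-t},$$

where $\beta$ is a Brownian motion in the filtration of $X$. The drift $g_t^\rho(X_t)$ is a martingale, square integrable for $t<1$. These facts apply to both $\mu$ and $\pi$, since $\log(d\pi/d\gamma)$ is concave and hence bounded above by an affine function.

For $\rho=\pi$, the law of $X_1$ given $X_t=y$ has density proportional to $\frac{d\pi}{d\gamma}(x)e^{-|x-y|^2/2(1-t)}$, so it is $\frac1{1-t}$-log-concave. By (2.2), the symmetric matrix

$$-\nabla g_t^\pi(y)=\frac{\mathrm{Id}}{1-t}-\frac{\mathrm{Cov}(X_1|X_t=y)}{(1-t)^2}$$

satisfies

$$0\preceq-\nabla g_t^\pi\preceq(1-t)^{-1}\mathrm{Id}.\tag{5.1}$$

Now let $X$ be the Föllmer process of $\mu$. By (5.1), the equation $dX'_t=g_t^\pi(X'_t)dt+d\beta_t$, $X_0'=0$, has a unique strong solution on $[0,1)$ with the same $\beta$. This solution is a Föllmer process of $\pi$. It is Markov in the filtration of $X$, so its drift is a martingale in that filtration. Define

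$$M_t=g_t^\mu(X_t)-g_t^\pi(X_t'),\qquad N_t=g_t^\pi(X_t')-g_t^\pi(X_t),$$

$$v_t=M_t+N_t,\qquad L_t=\frac{X_t-X_t'}t=\frac1t\int_0^tM_s\,ds.$$

Then $M$ is a martingale. Integrating (5.1) along the segment from $X_t'$ to $X_t$ gives

$$\langle N_t,L_t\rangle\ge\frac{1-t}t|N_t|^2.\tag{5.2}$$

The density between the two path laws on $[0,t]$ depends only on the position at time $t$. Also $v_t=(g_t^\mu-g_t^\pi)(X_t)$. So the entropy form of Girsanov's theorem [F, Le] gives

$$h(t):=H(\mathrm{Law}\,X_t\,|\,\mathrm{Law}\,X_t')=\tfrac12\int_0^t\mathbb E|v_s|^2ds.$$

Since $2X_{1/2}\sim\mu*\gamma$ and $2X'_{1/2}\sim\pi*\gamma$, we have $D=h(1)-2h(1/2)$.

Put $\psi(t)=\mathbb E|L_t|^2$. This function is continuous on $(0,1]$ and bounded near $0$. Direct differentiation gives

$$\frac d{dt}\big(t|L_t|^2\big)=|M_t|^2-|M_t-L_t|^2=|v_t|^2-|v_t-L_t|^2-2\langle N_t,L_t\rangle.\tag{5.3}$$

Consequently

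$$e(t):=h(t)-\tfrac t2\psi(t)=\tfrac12\int_0^t\mathbb E\big[|v_s-L_s|^2+2\langle N_s,L_s\rangle\big]ds\ge0.$$

Moreover $e(1)\le\delta_T(\mu)$, because $(X_1,X_1')$ couples $\mu$ and $\pi$.

The martingale property gives $\mathbb E\langle L_t,M_t\rangle=\frac1t\int_0^t\mathbb E|M_s|^2ds$. Together with the first identity in (5.3), this yields

$$\psi'(t)=\frac2t\,\mathbb E\langle L_t,M_t-L_t\rangle=\frac2{t^2}\int_0^t\mathbb E|M_s-L_s|^2ds.$$

We have $|M_s-L_s|^2\le\frac32|v_s-L_s|^2+3|N_s|^2$. By Fubini's theorem and (5.2),

$$\tfrac12\big(\psi(1)-\psi(\tfrac12)\big)=\int_0^1\min\Big\{1,\frac{1-s}s\Big\}\,\mathbb E|M_s-L_s|^2ds\le3e(1).$$

Therefore

$$D=e(1)-2e(\tfrac12)+\tfrac12\big(\psi(1)-\psi(\tfrac12)\big)\le4e(1)\le4\delta_T(\mu).$$

This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

Here $\pi=\gamma$, and we identify Gaussian measures with their densities. We use the standard fact that $D$ and $\delta_{LS}$ are unchanged when the reference measure $\gamma$ is replaced by any $\gamma_m$.

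**Lower bounds.** Let $\mu=\sum_jw_j\nu_j$, and let $U$ be the mixture label. By (4.5) and $I(U;Y)\le I(U;X)\le S(w)$,

$$D(\mu)\le S(w)+\sum_jw_jD(\nu_j).$$

Convexity of $J(\cdot|\gamma)$ and the bound $\sum_jw_jH(\nu_j|\gamma)\le H(\mu|\gamma)+S(w)$ give the same inequality for $\delta_{LS}$. Now use $D(\nu_j)\le H(\nu_j|\gamma_{m_j})$ and $\delta_{LS}(\nu_j)\le\frac12J(\nu_j|\gamma_{m_j})$. This proves the lower bounds in (1.5) and (1.6). The upper bound in (1.5) follows from (1.2).

**A smooth decomposition.** Take the partition from Theorem 1, and let $\mathcal E\le C_0\delta_{LS}(\mu)$ be the left side of (1.2). Put $\kappa=\sum_jp_j^2\le1$, and let $q$ give mass $q_j=p_j^2/\kappa$ to $m_j$. Define

$$\lambda_j(x)=\frac{q_j\gamma_{m_j}(x)}{(q*\gamma)(x)},\qquad w_j=\int\lambda_j\,d\mu,\qquad\nu_j=\frac{\lambda_j\mu}{w_j}.$$

Then $\mu=\sum_jw_j\nu_j$ and $\frac{d\nu_j}{d\gamma_{m_j}}=\frac{q_j}{w_j}\frac{d\mu}{d(q*\gamma)}$. Hence

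$$\sum_jw_jJ(\nu_j|\gamma_{m_j})=J(\mu|q*\gamma),\qquad\sum_jw_jH(\nu_j|\gamma_{m_j})=H(\mu|q*\gamma)-H(w|q).\tag{6.1}$$

**Entropy bounds.** Since $H(p|q)=S(p)+\log\kappa$, data processing gives

$$H(\mu|q*\gamma)\le H(p|q)+\sum_ip_iH(\mu_i|\gamma_{m_i})=\mathcal E+\log\kappa.$$

Every probability vector $a$ satisfies $H(a|q)=2H(a|p)+S(a)+\log\kappa$. Taking $a=q$ gives $S(q)\le-\log\kappa$. Next take $a=w$, noting that $H(w|q)\le H(\mu|q*\gamma)$ by (6.1). We obtain

$$S(q)+H(\mu|q*\gamma)\le\mathcal E,\qquad S(w)\le\mathcal E.\tag{6.2}$$

**The cost of smoothing.** For each $i$, let

$$F_i(x)=\sum_jp_j\sqrt{\gamma_{m_j}(x)/\gamma_{m_i}(x)}\;e^{|m_j-m_i|^2/8}.$$

Then $\int F_i\,d\gamma_{m_i}=1$, so the Donsker–Varadhan inequality gives $\int\log F_i\,d\mu_i\le H(\mu_i|\gamma_{m_i})$. Also

$$p_j\sqrt{\gamma_{m_j}/\gamma_{m_i}}=p_i\sqrt{\lambda_j/\lambda_i}\ge p_i\lambda_j.$$

Put $\bar m(x)=\sum_j\lambda_j(x)m_j$. By Jensen's inequality,

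$$\log\frac{F_i}{p_i}\ge\tfrac18\sum_j\lambda_j|m_j-m_i|^2\ge\tfrac18\sum_j\lambda_j|m_j-\bar m|^2.$$

Integrating against $p_i\mu_i$ and summing over $i$ gives

$$\int\sum_j\lambda_j|m_j-\bar m|^2d\mu\le8\mathcal E.\tag{6.3}$$

**Fisher information.** We have $\nabla\log\lambda_j=m_j-\bar m$ and $\sum_j\lambda_j\nabla\log\lambda_j=0$. Expanding the square and using (6.3),

$$\sum_jw_jJ(\nu_j|\gamma)\le J(\mu|\gamma)+8\mathcal E.$$

By convexity, $\sum_jw_jH(\nu_j|\gamma)\ge H(\mu|\gamma)$. Thus $\sum_jw_j\delta_{LS}(\nu_j)\le\delta_{LS}(\mu)+4\mathcal E$. Finally, by (6.1) and (6.2),

$$\tfrac12J(\mu|q*\gamma)=\sum_jw_j\big[\delta_{LS}(\nu_j)+H(\nu_j|\gamma_{m_j})\big]\le\delta_{LS}(\mu)+5\mathcal E.$$

Together with (6.1) and (6.2), this proves (1.4) and the upper bound in (1.6). ∎

## 7. Consequences

**Corollary 6 (a single tilt).** *For every $1$-log-concave $\pi$ there is $m\in\mathbb R^n$ such that, for all $0<a<1$,*

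$$\int\Big(\frac{d\mu}{d\pi_m}\Big)^ad\pi_m\ge e^{-\max(a,1-a)\,C_0D(\mu)}.$$

*In particular, $\int(\sqrt{d\mu}-\sqrt{d\pi_m})^2\le C_0\min\{\delta_{LS}(\mu),4\delta_T(\mu)\}$.*

*Proof.* By (1.2), some $i$ satisfies $\log(1/p_i)+H(\mu_i|\pi_{m_i})\le C_0D(\mu)$. Take $m=m_i$. Since $\mu\ge p_i\mu_i$, Jensen's inequality bounds the integral below by $p_i^ae^{-(1-a)H(\mu_i|\pi_m)}$. For the last assertion take $a=1/2$ and use $1-e^{-x}\le x$. ∎

For the Gaussian log-Sobolev deficit, a dimension-free Hellinger bound is due to [DEFFL]. Corollary 6 extends it to both deficits and to all $\pi$.

**Corollary 7 (subgaussian measures).** *Let $\pi=\gamma$, and suppose that $\int e^{\langle z,x\rangle}d\mu\le e^{K|z|^2/2}$ for all $z$, where $K\ge1$. Then*

$$H(\mu|\gamma)\le C_0K\min\{\delta_{LS}(\mu),4\delta_T(\mu)\}.$$

*Proof.* Let $b_i=b(\mu_i)$. Jensen's inequality gives $p_ie^{\langle z,b_i\rangle}\le e^{K|z|^2/2}$. Taking $z=b_i/K$ yields $|b_i|^2/2\le K\log(1/p_i)$. Hence

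$$H(\mu_i|\gamma)=H(\mu_i|\gamma_{b_i})+\tfrac12|b_i|^2\le H(\mu_i|\gamma_{m_i})+K\log(1/p_i).$$

Average over $i$, and use convexity of $H(\cdot|\gamma)$ and Theorem 1. ∎

Unlike the estimates of [FIL, M] mentioned in the introduction, this needs no Poincaré inequality.

Finally, let $P_t$ be the Ornstein–Uhlenbeck semigroup, and take all norms with respect to $\gamma$. For $f\ge0$ and $r>1$, let

$$[f]_r=\sup_m\int f\,(d\gamma_m/d\gamma)^{1-1/r}d\gamma.$$

This is the largest correlation of $f$ with an exponential of unit $L^{r'}$ norm, where $r'=r/(r-1)$. In particular, $[f]_r\le\|f\|_r$.

**Corollary 8 (refined hypercontractivity).** *Let $1<r<s<\infty$, $e^{2t}=\frac{s-1}{r-1}$ and $\eta=\exp\big(-\frac1{C_0}(\frac1r-\frac1s)\big)$. Then every nonnegative $f\in L^r(\gamma)$ satisfies*

$$\|P_tf\|_s\le\|f\|_r^{\eta}\,[f]_r^{1-\eta}.$$

*Proof.* By density, we may assume that $f$ is a positive constant plus a nonnegative smooth function of compact support. For $0\le\tau\le t$, put

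$$k=k(\tau)=1+(r-1)e^{2\tau},\qquad f_\tau=P_\tau f,\qquad\rho^{(\tau)}=f_\tau^k\gamma/\|f_\tau\|_k^k.$$

The self-adjoint operator $P_\tau$ maps the exponentials of unit $L^{k'}$ norm onto those of unit $L^{r'}$ norm. Thus $[f_\tau]_k=[f]_r$.

Let $F(\tau)=\log(\|f_\tau\|_k/[f]_r)$. Corollary 6 with $a=1/k$ gives $F(\tau)\le C_0\delta_{LS}(\rho^{(\tau)})$. Gross's differentiation formula [G] reads

$$F'(\tau)=-\frac{\dot k}{k^2}\,\delta_{LS}(\rho^{(\tau)}).$$

Hence $F'\le-\dot kF/(C_0k^2)$, and integration gives $F(t)\le\eta F(0)$. ∎

## References

- [A] T. Austin, *Measure concentration and the weak Pinsker property*, Publ. Math. IHÉS 128 (2018).
- [AGS] L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed., Birkhäuser, 2008.
- [BGL] D. Bakry, I. Gentil, M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.
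- [BL] H. Brascamp, E. Lieb, *On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems*, J. Funct. Anal. 22 (1976).
- [DEFFL] J. Dolbeault, M. Esteban, A. Figalli, R. Frank, M. Loss, *Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence*, Camb. J. Math. (2025).
- [DM] P. Dupuis, Y. Mao, *Formulation and properties of a divergence used to compare probability measures without absolute continuity*, arXiv, November 2019.
- [EL] R. Eldan, M. Ledoux, *A dimension-free reverse logarithmic Sobolev inequality for low-complexity functions in Gaussian space*, arXiv:1903.07093.
- [ELS] R. Eldan, J. Lehec, Y. Shenfeld, *Stability of the logarithmic Sobolev inequality via the Föllmer process*, arXiv:1903.04522.
- [F] H. Föllmer, *An entropy approach to the time reversal of diffusion processes*, in Stochastic Differential Systems, Springer, 1985.
- [FIL] M. Fathi, E. Indrei, M. Ledoux, *Quantitative logarithmic Sobolev inequalities and stability estimates*, arXiv:1410.6922.
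- [G] L. Gross, *Logarithmic Sobolev inequalities*, Amer. J. Math. 97 (1975).
- [GSV] D. Guo, S. Shamai, S. Verdú, *Mutual information and minimum mean-square error in Gaussian channels*, IEEE Trans. Inform. Theory 51 (2005).
- [KP] Kristály, Pîrvuceanu, *Quantitative stability for Bakry–Émery log-Sobolev and Talagrand inequalities*, arXiv:2608.07996.
- [KZ] I. Kontoyiannis, J. Zhang, *Arbitrary source models and Bayesian codebooks in rate-distortion theory*, IEEE Trans. Inform. Theory 48 (2002).
- [L] J. Lehec, *Representation formula for the entropy and functional inequalities*, Ann. Inst. H. Poincaré Probab. Statist. 49 (2013).
- [Le] C. Léonard, *Girsanov theory under a finite entropy condition*, Séminaire de Probabilités XLIV, 2012.
- [LE] C. T. Li, A. El Gamal, *Strong functional representation lemma and applications to coding theorems*, IEEE Trans. Inform. Theory 64 (2018).
- [M] D. Mikulincer, *Stability of Talagrand's Gaussian transport-entropy inequality via the Föllmer process*, arXiv:1906.05904.
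- [MR] J. M. Machado, J. P. G. Ramos, *A height transportation approach to the quantitative Prékopa–Leindler inequality*, arXiv:2611.03295.
- [OV] F. Otto, C. Villani, *Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality*, J. Funct. Anal. 173 (2000).
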